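\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\op{\operatorname}
\newcommand\Ext{\op{Ext}}
\newcommand\Tor{\op{Tor}}
\newcommand\Hom{\op{Hom}}
\newcommand\GL{\op{GL}}
\newcommand\SL{\op{SL}}
\newcommand\Lk{\op{Lk}}
\newcommand\GHilb{G\text{-}\op{Hilb}}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}

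\begin{document}
\title[McKay correspondence in all dimensions]
{McKay correspondence for Hilbert schemes of abelian group orbits in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite small abelian subgroup of $\GL(n)$, and $Y$ the
normalized birational component of $\GHilb(\bA^n)$. We prove that the
universal $G$-cluster embeds the derived category of $Y$ in that of
$[\bA^n/G]$ if and only if $K_Y$ is Cartier and nef. In that case $Y$ is
nonsingular and the tautological sheaves of the special representations form
a tilting bundle. For $G\subset\SL(n)$ this proves Reid's conjecture of 1997
for abelian groups in every dimension: whenever $\GHilb(\bA^n)$ is a crepant
resolution, its tautological sheaves form a basis of its $K$-theory and of its
derived category. No bound on the dimension of the fibers is needed.
\end{abstract}
\maketitle

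\section{Introduction.}
Fix an algebraically closed field $k$ and an integer $n\geq2$. Let $G$ be a
finite abelian subgroup of $\GL(n,k)$ whose order is invertible in $k$. We
suppose that $G$ is small, that is, it contains no pseudo-reflection. Put
$U=\bA^n_k$ and $X=U/G$.

The scheme $\GHilb(U)$ of $G$-clusters has a unique irreducible component
birational to $X$. Let $Y$ be its normalization and $f:Y\to X$ the natural
morphism. Let $\cZ\subset Y\times U$ be the universal cluster, with projections
$p:\cZ\to Y$ and $q:\cZ\to U$. The decomposition
$p_*O_\cZ=\bigoplus_\rho\cM_\rho\otimes\rho$ over the irreducible
representations $\rho$ defines the tautological line bundles $\cM_\rho$.
Between the bounded derived categories of coherent sheaves we have the functors
\begin{align*}
\Phi&:D(Y)\to D^G(U),&\Phi(\cF)&=\bR q_*p^*\cF,\\
\Psi&:D^G(U)\to D(Y),&\Psi(B)&=[p_*\bL q^*B]^G.
\end{align*}

Reid conjectured that if a finite subgroup of $\SL(n)$ has a crepant
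resolution as its $G$-Hilbert scheme, then the tautological sheaves form a
basis of the $K$-theory and of the derived category
\cite[Main Conjecture~4.1, Remark~4.2]{Reid97}. Our first result settles this
for abelian groups.

\begin{thm}\label{thm:reid}
Suppose that $G\subset\SL(n,k)$ and that $f$ is crepant. Then $Y$ is
nonsingular, $\Phi$ is an equivalence, and $\bigoplus_\rho\cM_\rho$ is a tilting
bundle. The classes of the $\cM_\rho$ form a $\ZZ$-basis of $K_0(Y)$.
\end{thm}

The conjecture is known for $n=2$ by \cite{GSV83} and \cite{KV00}, and for
$n=3$ by \cite{ItoNakajima00}, \cite{Craw05} and \cite{BKR01}. In higher
dimensions \cite{BKR01} requires $\dim Y\times_XY\leq n+1$. This holds for
Hilbert schemes of points on a surface \cite{Haiman02}, but for $n\geq4$ it
fails as soon as $Y$ contains a complete divisor. The refinement in
\cite{Logvinenko08} assumes bounds on the loci where the $\Ext$ groups between
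distinct clusters are nonzero. Kawamata \cite{Kawamata05} obtains equivalences
for projective toric crepant resolutions by composing steps of the minimal model
program, but this does not identify the functor given by $\cZ$.

Theorem~\ref{thm:reid} comes from a criterion valid for subgroups of $\GL(n,k)$.

\begin{thm}\label{thm:ff}
The functor $\Phi$ is fully faithful if and only if $K_Y$ is Cartier and
$f$-nef. In this case $Y$ is nonsingular and is a connected component of
$\GHilb(U)$.
\end{thm}

For $n=2$ the condition always holds, and we recover the cyclic case of
\cite{Ishii02}. In that dimension the image of $\Phi$ is governed by Wunram's
special representations \cite{Wunram88}, \cite{IshiiUeda15}. They give a tilting
bundle \cite{VdB04}, \cite{Craw11}, \cite{Wemyss11}, and they generate the ideal
of the universal cluster \cite{Ishii02}, \cite{IshiiNakamura}. In any dimension,
we call $\rho$ \emph{special} if $H^i(Y,\cM_\rho^\vee)=0$ for all $i>0$.

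\begin{thm}\label{thm:special}
Suppose that $K_Y$ is Cartier and $f$-nef.
\begin{enumerate}
\item For an irreducible representation $\rho$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\rho$ is special,
\item[(b)] $\cM_\rho\otimes\omega_Y$ is isomorphic to a tautological line bundle,
\item[(c)] $\Phi(\cM_\rho^\vee)\simeq O_U\otimes\rho$,
\item[(d)] $\Psi(O_0\otimes\rho^*)\neq0$.
\end{enumerate}
\item The $\cM_\rho$ with $\rho$ special form a $\ZZ$-basis of $K_0(Y)$, and their
sum is a tilting bundle. The essential image of $\Phi$ is the thick subcategory
generated by the $O_U\otimes\rho$ with $\rho$ special.
\item $\rho$ is special if and only if it occurs in $\Tor_i^{O_U}(O_{Z_y},O_0)$
for some $i$ and some cluster $Z_y$ with $y\in Y$. In particular the minimal
generators at the origin of the ideal $I_y$ of $Z_y$, and all their minimal
syzygies, consist of special representations.
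\end{enumerate}
\end{thm}

Two questions are left open. We do not treat non-abelian groups, and in
Theorem~\ref{thm:ff} we do not exclude further connected components of
$\GHilb(U)$.

The proof does not use the intersection theorem. Its first ingredient is a
structure theorem for the charts of $Y$ (Theorem~\ref{thm:structure}), which
extends to all dimensions the up and down triangles of \cite{Nakamura01} and
\cite{CrawReid02}. The second is a degree argument for piecewise linear maps.
The translation of $\Ext$ groups into the topology of polyhedra follows the
coherent-constructible correspondence \cite{FLTZ11}, \cite{FLTZ10}, but we prove
directly what we need of it.

The article is arranged as follows. In Section~\ref{sec:chambers} we describe
the tautological sheaves by rounding maps on the lattice of monomials.
Section~\ref{sec:local} determines the charts of $Y$. In
Section~\ref{sec:acyclic} we show that certain sets of monomials are acyclic.
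Theorem~\ref{thm:ff} is proved in Section~\ref{sec:ff}, and
Theorems~\ref{thm:special} and~\ref{thm:reid} in Section~\ref{sec:special}.
Section~\ref{sec:examples} contains examples in every dimension.

\section{Tautological sheaves and chambers}\label{sec:chambers}

\subsection{The fan of $Y$}
Choose coordinates in which $G$ is diagonal, and let $S=k[x_1,\dots,x_n]$. Put
$[n]=\{1,\dots,n\}$. We write $z(j)$ for the $j$-th coordinate of $z\in\RR^n$,
and order $\RR^n$ coordinatewise. Let $e_j$ be the standard basis,
$e_J=\sum_{j\in J}e_j$ and $\one=e_{[n]}$. For $m\in\ZZ^n$, let $\rho(m)$ be the
representation spanned by $x^m$. Let $M\subset\ZZ^n$ be the lattice of invariant
Laurent monomials and $N\subset\RR^n$ its dual lattice.

The variety $Y$ is toric and projective over $X$ \cite{Nakamura01},
\cite{CMT07}. Its fan $\Sigma$ has support $\RR^n_{\geq0}$. We denote by
$\Sigma(1)$ and $\tau(1)$ the sets of primitive ray generators of $\Sigma$ and of
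a cone $\tau$. We denote by $Y_\tau$ the chart of $\tau$, and by $D_v$ the
divisor of $v\in\Sigma(1)$. Put
\[
h_v(m)=\max\{v\cdot y\ ;\ y\in M,\ y\leq m\}\qquad(v\in\Sigma(1),\ m\in\ZZ^n).
\]
The function $h_v$ is integer valued and non-decreasing, and
$h_v(m+y)=h_v(m)+v\cdot y$ for $y\in M$. If $v(j)=0$, then $h_v(m)$ does not
depend on $m(j)$, because $|G|e_j\in M$. Since $G$ is small, $e_j\in\Sigma(1)$
and $h_{e_j}(m)=m(j)$.

The sheaf $p_*O_\cZ$ is a locally free quotient of $S\otimes_{S^G}O_Y$ of the same
generic rank. Hence it is the subsheaf $S\cdot O_Y$ of the function field of $U$.
On the chart of a maximal cone $\sigma$, the line bundle $\cM_{\rho(m)}$ is
therefore generated by a monomial $x^c\in S$. Put $r_\sigma(m)=m-c$. Then:
\begin{enumerate}
\item[(A1)] $r_\sigma(m)\in M$, $r_\sigma(m)\leq m$, and
$r_\sigma(m)-y\in\sigma^\vee$ for all $y\in M$ with $y\leq m$.
\end{enumerate}
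Thus $h_v(m)=v\cdot r_\sigma(m)$ for $v\in\sigma(1)$, and
\begin{equation}\label{eq:taut}
\cM_{\rho(m)}=x^m\cL_m,\qquad\text{where }\
\cL_m=O_Y\Bigl(\sum_vh_v(m)D_v\Bigr).
\end{equation}

We have $K_Y=-\sum D_v$, and a Cartier divisor on $Y$ is $f$-nef if and only if
it is globally generated \cite[Theorem~6.3.12]{CLS}. So $K_Y$ is Cartier and
$f$-nef if and only if every maximal cone $\sigma$ satisfies:
\begin{enumerate}
\item[(A2)] there is $w_\sigma\in M$ with $v\cdot w_\sigma=1$ for
$v\in\sigma(1)$ and $v\cdot w_\sigma\geq1$ for all $v\in\Sigma(1)$.
\end{enumerate}

\begin{defn}
Let $M\subset\ZZ^n$ be a sublattice of finite index and $\Sigma$ a rational fan
with support $\RR^n_{\geq0}$. The pair $(M,\Sigma)$ is \emph{admissible} if every
maximal cone has a map $r_\sigma$ and an element $w_\sigma$ satisfying (A1) and
(A2).
\end{defn}

\begin{rem}\label{rem:faces}
For $J\subset[n]$, let $M_J$ be the projection of $M$ to $\ZZ^J$, and $\Sigma_J$
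the set of cones of $\Sigma$ contained in $\RR^J$. If $(M,\Sigma)$ is admissible,
so is $(M_J,\Sigma_J)$, with the same functions $h_v$. Indeed, for a maximal cone
$\tau$ of $\Sigma_J$, choose a maximal cone $\sigma\supset\tau$ and project
$r_\sigma$ and $w_\sigma$. Condition (A1) persists because an element of $M_J$
below the projection of $m$ lifts to an element of $M$ below $m$.
\end{rem}

From now until the end of Section~\ref{sec:acyclic}, $(M,\Sigma)$ is an
admissible pair. The coordinate rays belong to $\Sigma$, so (A2) gives
$w_\sigma\geq\one$.

\subsection{Chambers}
Let $\cT$ be the triangulation of $\RR^n$ whose simplices are the chains
$m_0<\dots<m_l\leq m_0+\one$ in $\ZZ^n$. A maximal simplex is called a
\emph{chamber}. Its vertices satisfy $m_l=m_{l-1}+e_{j_l}$, where
$j_1,\dots,j_n$ is a permutation of $[n]$.

Given a chamber and a maximal cone $\sigma$, put $y_l=r_\sigma(m_l)$. For $j=j_l$
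we define the \emph{jump in direction $j$} and the set of rays which jump:
\[
d_j=y_l-y_{l-1}\in\sigma^\vee,\qquad K_j=\{v\in\sigma(1)\ ;\ v\cdot d_j\neq0\}.
\]

\begin{lemma}\label{lem:jump}
\begin{enumerate}
\item $h_v(m+\one)\leq h_v(m)+1$ for all $v\in\Sigma(1)$. Hence the sets $K_j$ are
disjoint, and $v\cdot d_j=1$ for $v\in K_j$.
\item If $j=j_l$ and $d_j\neq0$, then $y_l(j)=m_l(j)$. Hence $y_i(j)<y_l(j)$ for
$i<l$, and $y_i(j)\leq y_l(j)$ for $i>l$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a maximal cone $\sigma\ni v$ we have
$h_v(m+\one)\leq h_v(m+w_\sigma)=h_v(m)+1$. This proves (1).

If $y_l(j)<m_l(j)$, then $y_l\leq m_{l-1}$. By (A1) we get $-d_j\in\sigma^\vee$,
so $d_j=0$. The last assertion of (2) follows from $y_i\leq m_i$.
\end{proof}

\begin{lemma}\label{lem:order}
Let $\sigma$ be a maximal cone.
\begin{enumerate}
\item $\sigma(1)$ is a basis of the dual lattice $N$ of $M$.
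\item Let $v_1,\dots,v_n$ be any numbering of $\sigma(1)$, and $u_1,\dots,u_n$ the
dual basis of $M$. Then some chamber has $y_l=u_1+\dots+u_l$ for $0\leq l\leq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $r_\sigma$ to a map $R_\sigma:\RR^n\to\RR^n$ which is affine on the
simplices of $\cT$. Since $R_\sigma-\op{id}$ is $M$-periodic, it is bounded, so
$R_\sigma$ is surjective. Hence the jumps $d_1,\dots,d_n$ are linearly independent
for some chamber. For this chamber every $K_j$ is nonempty and every
$v\in\sigma(1)$ lies in some $K_j$. By Lemma~\ref{lem:jump}~(1), $\sigma(1)$ is
the basis dual to $d_1,\dots,d_n$. As $d_j\in M$ and $\sigma(1)\subset N$, this
proves (1).

Let $\cT'$ be the triangulation defined like $\cT$, using the basis $u_i$ of $M$ in
place of the basis $e_i$ of $\ZZ^n$. By Lemma~\ref{lem:jump}~(1), $R_\sigma$ maps
each chamber onto a simplex of $\cT'$. By surjectivity, each maximal simplex of
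$\cT'$ is the image of a chamber. This proves (2).
\end{proof}

\section{Local structure of $Y$}\label{sec:local}
Fix a maximal cone $\sigma$, with rays $v_1,\dots,v_n$ and dual basis
$u_1,\dots,u_n$. We regard the $u_i$ as the rows of a matrix, and write
$u_K=\sum_{i\in K}u_i$. Identifying $v_i$ with $i$, we have $d_j=u_{K_j}$.
Moreover $u_{[n]}=w_\sigma\geq\one$.

\subsection{Walls}
\begin{lemma}\label{lem:wall}
Each $u_i$ has at most three nonzero coordinates. Exactly one or two of them are
positive.
\end{lemma}
\begin{proof}
We may take $i=1$. Let $\tau$ be the facet spanned by $v_2,\dots,v_n$. If $\tau$
lies in the boundary of $\RR^n_{\geq0}$, then $u_1$ is a positive multiple of some
$e_j$. Otherwise $\tau$ is a facet of a second maximal cone $\sigma'$, with one
further ray $v'$. By Lemma~\ref{lem:order}~(1) there are integers $b_l$ with
\[
v_1+v'=b_2v_2+\dots+b_nv_n.
\]
We number the rays so that $b_2\leq\dots\leq b_n$. Pairing with $w_\sigma$ gives
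$\sum b_l\geq2$. Since $v_1\cdot u_1=1$ and $v'\cdot u_1=-1$, the vector $u_1$
has a positive and a negative coordinate. It remains to bound its support.

The difference $r_\sigma(m)-r_{\sigma'}(m)$ is orthogonal to $\tau$, and it lies
in $\sigma^\vee$ by (A1). So it equals $\delta(m)u_1$, where
\[
\delta(m)=h_{v_1}(m)+h_{v'}(m)-\sum_{l\geq2}b_lh_{v_l}(m)\geq0.
\]
Take the chamber of Lemma~\ref{lem:order}~(2), and put $\delta_l=\delta(m_l)$.
For $2\leq l\leq n$ we have
\[
\delta_l-\delta_{l-1}=-b_l+\epsilon_l,\qquad
\epsilon_l=h_{v'}(m_l)-h_{v'}(m_{l-1})\geq0,
\]
and $\sum\epsilon_l\leq1$ by Lemma~\ref{lem:jump}~(1). In particular
$\delta_1>\delta_n\geq0$.

Let $t$ be the largest index with $b_t\leq0$, and put $t=1$ if there is none. Then
$0<\delta_1\leq\dots\leq\delta_t$. Also $\delta_t\geq\dots\geq\delta_n\geq0$, and
at most one of the inequalities between consecutive $\delta_l$ in this chain is an
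equality. Hence at most two of $\delta_2,\dots,\delta_n$ vanish.

For $l\geq2$ the ray $v_l$ belongs to both cones, so both $r_\sigma$ and
$r_{\sigma'}$ jump between $m_{l-1}$ and $m_l$. By Lemma~\ref{lem:jump}~(2), their
values at $m_l$ have the same coordinate in position $j_l$. That is,
$\delta_l\,u_1(j_l)=0$. So the support of $u_1$ consists of at most $j_1$ and two
further indices.
\end{proof}

\subsection{The charts}
\begin{thm}\label{thm:structure}
After renumbering the rows, there is a partition
$[n]=B_0\sqcup B_1\sqcup\dots\sqcup B_r$, with $|B_s|=3$ for $s\geq1$, such that
the following is true.
\begin{enumerate}
\item If $i\in B_0$, then $u_i(i)>0$ and $u_i(j)\leq0$ for $j\neq i$.
\item If $s\geq1$, then the rows $u_i$ with $i\in B_s$ are supported on $B_s$.
For distinct $i,j\in B_s$ we have $u_i(j)>0$ and $u_i(j)+u_j(j)\leq0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $P_j=\{i;\ u_i(j)>0\}$. Every $K\supset P_j$ has
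$u_K(j)\geq w_\sigma(j)\geq1$. We first show that
\begin{equation}\label{eq:PP}
u_{P_l}(j)\leq0\qquad(l\neq j).
\end{equation}
Suppose that $u_{P_l}(j)\geq1$. Order the rows in four consecutive groups: those
outside $P_j\cup P_l$, then $P_j\setminus P_l$, then $P_l\setminus P_j$, and
finally $P_j\cap P_l$. Let $K$ be a nonempty final segment.

We have $u_K(l)\geq1$, because $K\subset P_l$ or $K\supset P_l$. We also have
$u_K(j)\geq1$. This is clear if $K\subset P_j\cap P_l$ or $K\supset P_j$, and in
the remaining cases $u_K(j)\geq u_{P_l}(j)$. Now take the chamber given by
Lemma~\ref{lem:order}~(2) for this ordering. One of the directions $j,l$ is not
the last direction of the chamber, and this contradicts Lemma~\ref{lem:jump}~(2).
Thus \eqref{eq:PP} holds.

Next we show that $u_i$ is positive only in column $j$ if and only if
$P_j=\{i\}$. If $P_j=\{i\}$, then $u_i(l)\leq0$ for $l\neq j$ by \eqref{eq:PP}.
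Conversely, suppose that $u_i$ is positive only in column $j$, and let $i'\neq i$.
Apply Lemma~\ref{lem:order}~(2) to an ordering which begins with $i,i'$.
Lemma~\ref{lem:jump}~(2) gives first $j_1=j$ and then $u_{i'}(j)\leq0$.

This matches the rows having one positive entry with the columns having one
positive entry. Let $B_0$ be the set of these columns, and number the rows
accordingly.

The remaining rows and columns are equal in number, and their positive entries lie
in the square submatrix which they span. Each of these rows has exactly two
positive entries by Lemma~\ref{lem:wall}, and each of these columns has at least
two. So each of these columns has exactly two. The sets $P_j$ with $j\notin B_0$
are therefore the edges of a $2$-regular graph on the remaining rows. By
\eqref{eq:PP} there are no double edges.

If an edge $P_j$ lay on a cycle of length at least four, the two adjacent edges
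$P_l$ and $P_{l'}$ would be disjoint and would cover $P_j$. Then
\[
1\leq u_{P_l\cup P_{l'}}(j)=u_{P_l}(j)+u_{P_{l'}}(j)\leq0,
\]
which is absurd. So the graph is a union of triangles. Let $B_s$ be the set of
columns of a triangle, and number its rows so that $P_j=B_s\setminus\{j\}$ for
$j\in B_s$. Then \eqref{eq:PP} gives the inequality in (2). In particular
$u_j(j)<0$. So $u_j$ has three nonzero coordinates in $B_s$, and it has no others
by Lemma~\ref{lem:wall}.
\end{proof}

For $G\subset\SL(3,k)$, the cases $r=0$ and $r=1$ are the two kinds of triangles
in \cite{Nakamura01} and \cite{CrawReid02}.

\subsection{The matrix of jumps}
\begin{prop}\label{prop:det}
Fix a chamber. Let $W$ be the matrix with columns $d_1,\dots,d_n$, and let
$A=\{j;\ d_j\neq0\}$. Then the principal submatrix $W_A$ has positive determinant.
\end{prop}
\begin{proof}
The empty determinant is $1$. Let $s\geq1$. The $u_i$ with $i\in B_s$ span
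$\RR^{B_s}$, so $v_i(j)=0$ for $i\notin B_s$ and $j\in B_s$. For such $i$ and $j$
the function $h_{v_i}$ does not depend on $m(j)$. Hence, for $j\in B_s$, we have
$K_j\subset B_s$, and $d_j$ is supported on $B_s$. So $W_A$ is block triangular,
with diagonal blocks indexed by the sets $A\cap B_s$, $s\geq0$. Recall also that
$d_j(j)\geq1$ for $j\in A$, by Lemma~\ref{lem:jump}~(2).

Let $j\in A\cap B_0$. Since $P_j=\{j\}$, we have $j\in K_j$. Therefore
$d_i(j)\leq0$ for $i\neq j$, and $\sum_{i\in A\cap B_0}d_i(j)\geq w_\sigma(j)\geq1$.
So the block of $A\cap B_0$ is strictly diagonally dominant with positive diagonal,
and its determinant is positive.

Now let $B=B_s$ with $s\geq1$, say $B=\{1,2,3\}$. We may assume that
$|A\cap B|\geq2$, say $1,2\in A$. For $j\in B$ we have $u_B(j)\geq1$. For a nonempty
proper subset $K\subset B$, Theorem~\ref{thm:structure}~(2) shows that
$u_K(j)\geq1$ if $j\notin K$ and $u_K(j)\leq0$ if $j\in K$. So $K_1$ and $K_2$ are
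disjoint nonempty sets with $1\notin K_1$ and $2\notin K_2$. We claim that
\[
D:=d_1(1)d_2(2)-d_1(2)d_2(1)>0.
\]
There are three cases for $(K_1,K_2)$.
\begin{enumerate}
\item[(i)] It is $(\{3\},\{1\})$ or $(\{2\},\{3\})$. Then $d_1(2)d_2(1)\leq0$, so
$D>0$.
\item[(ii)] It is $(\{2,3\},\{1\})$ or $(\{2\},\{1,3\})$. Then $d_1+d_2=u_B$ and
$d_1(2)\leq0$. So $D=d_1(1)u_B(2)-d_1(2)u_B(1)>0$.
\item[(iii)] It is $(\{2\},\{1\})$. We show that this does not occur. By symmetry,
assume that direction $2$ precedes direction $1$ in the chamber. Let $E$ be the
union of the $K_j$ over the directions strictly between them. By
Lemma~\ref{lem:jump}~(2),
\[
u_{E\cup\{1,2\}}(1)\geq1,\qquad u_E(2)\leq0.
\]
As $u_{\{1,2\}}(1)\leq0$ and $P_1=\{2,3\}$, the first inequality gives $3\in E$.
Then $E\cup\{1,2\}\supset P_2$, so $u_E(2)\geq1-u_{\{1,2\}}(2)\geq1$. This is a
contradiction.
\end{enumerate}

This settles the case $|A\cap B|=2$. If $|A\cap B|=3$, the columns of the block are
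$u_1,u_2,u_3$ in some order. The block is then invertible, and the rows of its
inverse are restrictions of the non-negative vectors $v_1,v_2,v_3$. By Cramer's
rule, $D$ divided by the determinant of the block is an entry of the inverse. So
this determinant is positive.
\end{proof}

\section{Acyclic sets of monomials}\label{sec:acyclic}

\subsection{Topological preliminaries}
Homology has coefficients in $k$. A space or a simplicial complex is \emph{acyclic}
if it is nonempty and its reduced homology vanishes.

We use the following standard facts about a full subcomplex of a simplicial
complex. It is a deformation retract of its open star, which is the set of points
having a positive barycentric coordinate at one of its vertices. If $g$ is affine on
simplices, then $\{g>t\}$ deformation retracts onto the full subcomplex on the
vertices where $g>t$.

\begin{lemma}\label{lem:top}
\begin{enumerate}
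\item Let $\phi:\RR^n\to\RR^n$ be a proper continuous map of degree one. Suppose it
is affine with positive determinant on each maximal cell of a locally finite
polyhedral subdivision. Then $\phi$ is a homeomorphism.
\item Consider a finite family of open subsets of a space, or of subcomplexes of a
complex. The unions of all nonempty subfamilies are acyclic if and only if the
intersections of all nonempty subfamilies are acyclic.
\item Let $g_1,\dots,g_s$ be continuous functions on an oriented manifold $Z$. If
$\{\sum\alpha_ig_i>0\}$ is acyclic whenever all $\alpha_i>0$, then
$\bigcup_i\{g_i>0\}$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) the fibers are finite. The local degree at $z$ is the number of preimages
near $z$ of a general point close to $\phi(z)$. We may take this point in the image
of a cell containing $z$, so the local degree is at least one. The local degrees
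over a fiber add up to one. Hence $\phi$ is bijective, and being proper it is a
homeomorphism.

Part (2) follows by induction from the Mayer--Vietoris sequence.

For (3), let $\Delta$ be the open simplex of the $\alpha$ with $\sum\alpha_i=1$. Let
$\Omega\subset Z\times\Delta$ be the open set where $\sum\alpha_ig_i(z)>0$. The
projection $\Omega\to\Delta$ has acyclic fibers. The projection
$\Omega\to\bigcup\{g_i>0\}$ has nonempty convex fibers. For either projection
$\pi$, base change and Poincar\'e duality on the fibers show that the trace map
$\bR\pi_!k[d]\to k$ is an isomorphism, where $d$ is the fiber dimension. By
Poincar\'e duality again, $\Omega$ has the homology of either base.
\end{proof}

\subsection{Perturbation of the rounding maps}
We complete $\Sigma$ to a fan $\overline\Sigma$. Its maximal cones are
\[
\sigma=\tau+\sum_{j\notin J}\RR_{\geq0}(-e_j),\qquad
J\subset[n],\quad\tau\text{ a maximal cone of }\Sigma_J.
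\]
This fan is simplicial with support $\RR^n$. For $v\in\Sigma(1)$, let $H_v$ be the
extension of $h_v$ to $\RR^n$ which is affine on the simplices of $\cT$. Put
$H_{-e_j}(z)=-z(j)$. Given $\eta\geq0$ and $\eps>0$, we define
\[
F_v(z)=H_v(z)+\eps\,\tilde v\cdot z,\qquad
\tilde v=\begin{cases}v+\eta\one&(v\in\Sigma(1)),\\ v&(v=-e_j).\end{cases}
\]
We extend $v\mapsto F_v$ linearly on each cone of $\overline\Sigma$. This gives a
function $F_\lambda$ for every $\lambda\in\RR^n$.

For a maximal cone $\sigma$ of $\overline\Sigma$, let $\phi_\sigma:\RR^n\to\RR^n$ be
the map such that $F_\lambda(z)=\lambda\cdot\phi_\sigma(z)$ for all
$\lambda\in\sigma$. For a chamber $c$, let $\psi_c(\lambda)$ be the gradient of
$F_\lambda$ on $c$.

\begin{prop}\label{prop:homeo}
There is $\eta_0>0$ with the following property. For each $\eta\in[0,\eta_0]$ and
all sufficiently small $\eps>0$, all the maps $\phi_\sigma$ and $\psi_c$ are
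homeomorphisms of $\RR^n$.
\end{prop}
\begin{proof}
The linear part of $\phi_\sigma$ on $c$ is $W+\eps E$. Here $W$ is the direct sum of
the matrix of jumps of $\tau$, taken for the pair $(M_J,\Sigma_J)$, and the identity
on the coordinates outside $J$. The matrix $E$ depends only on $\sigma$ and $\eta$,
and it tends to the identity as $\eta\to0$. On $\sigma$, the map $\psi_c$ is the
transpose of $W+\eps E$.

Let $A$ be the set of nonzero columns of $W$. Then
\[
\det(W+\eps E)=\eps^{\,n-|A|}\bigl(D(\eta)+O(\eps)\bigr),
\]
where $D$ is a polynomial and $D(0)=\det W_A$. This is positive by
Remark~\ref{rem:faces} and Proposition~\ref{prop:det}. Up to translation by $M$
there are only finitely many pairs $(\sigma,c)$. So all these determinants are
positive for $\eta$ and $\eps$ as stated.

The map $\phi_\sigma$ differs from the linear map $1+\eps E$ by a bounded map. Hence
it is proper of degree one when $\eps$ is small.

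The map $\psi_c$ is positively homogeneous and injective on each cone, so it is
proper. Write $\lambda=\lambda^+-\lambda^-$, where $\lambda^\pm\geq0$ have disjoint
supports. Then
\[
\psi_c(\lambda)=\psi_c(\lambda^+)-(1+\eps)\lambda^-,
\]
and $\psi_c(\lambda^+)\geq0$ because the $h_v$ are non-decreasing. So a point of the
open negative orthant has exactly one preimage, which lies in that open orthant.
Hence $\psi_c$ has degree one. Now apply Lemma~\ref{lem:top}~(1).
\end{proof}

\subsection{Upper links}
Let $g$ be affine on the simplices of $\cT$, and constant on a nonempty simplex
$\theta$. We denote by $\Lk^+(\theta,g)$ the full subcomplex of the link of $\theta$
on the vertices where $g>g(\theta)$.

\begin{prop}\label{prop:link}
Take $\eta$ and $\eps$ as in Proposition~\ref{prop:homeo}. Let
$g=F_\lambda-F_{\lambda'}$ with $\lambda\neq\lambda'$.
\begin{enumerate}
\item If $g$ is constant on $\theta$, then $\Lk^+(\theta,g)$ is acyclic.
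\item For every $t\in\RR$, the set $\{g>t\}$ is acyclic.
\end{enumerate}
\end{prop}
\begin{proof}
We prove (1) by descending induction on $\dim\theta$. Let $\Lambda_\theta$ be the
space of pairs $\lambda\neq\lambda'$ for which $g$ is constant on $\theta$. Choose a
chamber $c\supset\theta$. The homeomorphism $\psi_c\times\psi_c$ identifies
$\Lambda_\theta$ with
\begin{equation}\label{eq:pairs}
\{(\xi,\xi')\ ;\ \xi-\xi'\text{ is nonzero and orthogonal to the edges of }\theta\}.
\end{equation}
If $\theta$ is a chamber, this set is empty and there is nothing to prove.

We claim that the reduced homology of $\Lk^+(\theta,g)$ is locally constant on
$\Lambda_\theta$. Let $\tilde g$ correspond to a pair close to $(\lambda,\lambda')$.
Then $\Lk^+(\theta,\tilde g)$ contains $\Lk^+(\theta,g)$, and $g=g(\theta)$ at each of
its additional vertices. A simplex which is not in $\Lk^+(\theta,g)$ is uniquely of
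the form $\theta'\cup\theta''$. Here $\theta'\neq\emptyset$ consists of additional
vertices, and $\theta''$ is a possibly empty simplex of $\Lk^+(\theta\cup\theta',g)$.
Filter the relative chain complex by $\dim\theta'$. The graded pieces are sums of
shifts of the augmented chain complexes of the $\Lk^+(\theta\cup\theta',g)$. These are
exact by induction, and the claim follows.

Inside the set \eqref{eq:pairs} we can translate $\xi$ and $\xi'$ together until
$\xi$ is interior to $\psi_c(\sigma)$ for a maximal cone $\sigma$. We can then move
$\xi'$ towards $\xi$ until it also lies in $\psi_c(\sigma)$. By the claim, we may
therefore assume that $\lambda,\lambda'\in\sigma$. Then
$g=(\lambda-\lambda')\cdot\phi_\sigma$ is a nonzero linear form composed with a
homeomorphism.

Let $z$ be a point in the relative interior of $\theta$, and $O$ the union of the
relative interiors of the simplices containing $\theta$. The set
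$O^+=O\cap\{g>g(z)\}$ is homotopy equivalent to $\Lk^+(\theta,g)$. A homothety with
center $z$ and small ratio maps $O^+$ to itself and is homotopic to the identity. It
factors through the inverse image under $\phi_\sigma$ of a small open half-ball
centered at $\phi_\sigma(z)$, and this inverse image lies in $O^+$. So $O^+$ is
contractible. This proves (1).

For (2), let $\cT_{>t}$ be the full subcomplex on the vertices where $g>t$. We show
that $H_*(\cT,\cT_{>t})=0$. Define the \emph{level} of a simplex to be the minimum of
$g$ on it. The simplices of a fixed level $s$ span a subquotient of the chain complex
of $\cT$. Filter it by the dimension of the face $\theta$ on which $g=s$. The graded
pieces are sums of shifts of the augmented chain complexes of the $\Lk^+(\theta,g)$.
So this subquotient is exact by (1).

By $M$-periodicity, the differences of $g$ along the edges of $\cT$ take finitely
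many values. Let $\gamma$ be the least positive one. Given a relative cycle whose
lowest level is $s\leq t$, we can remove its part of level $s$ by adding a boundary.
This creates only finitely many new simplices, all of level at least $s+\gamma$.
After finitely many such steps, no simplex of level at most $t$ remains. Hence
$\cT_{>t}$ has the homology of $\RR^n$.
\end{proof}

\subsection{Two acyclicity statements}
For $A\subset\ZZ^n$, we denote by $|A|$ the full subcomplex of $\cT$ on $A$.

\begin{prop}\label{prop:box}
Let $\tau,\tau'\in\Sigma$. Let $a_v$ $(v\in\tau(1))$ and $b_v$ $(v\in\tau'(1))$ be
integers, with $a_v\leq b_v$ for the common rays. Let
\[
A=\{m\ ;\ h_v(m)\geq a_v\text{ for }v\in\tau(1),\ \
h_v(m)\leq b_v\text{ for }v\in\tau'(1)\}.
\]
Then $|A|$ is acyclic.
\end{prop}
\begin{proof}
Take $\eta=0$ and $\kappa=1/(4n)$. Put $\hat F_v=F_v/(1+\eps)$. Since
$H_v(z)-v\cdot z$ is bounded, we have $|\hat F_v-H_v|<\kappa$ everywhere when $\eps$
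is small. Consider the functions
\[
\hat F_v-a_v+\kappa\quad(v\in\tau(1)),\qquad
b_v+\kappa-\hat F_v\quad(v\in\tau'(1)).
\]
A positive combination of some of them is $(F_\lambda-F_{\lambda'})/(1+\eps)$ plus a
constant, with $\lambda\in\tau$ and $\lambda'\in\tau'$. If $\lambda\neq\lambda'$, the
set where it is positive is acyclic by Proposition~\ref{prop:link}~(2). If
$\lambda=\lambda'$, it is a positive constant, because $a_v\leq b_v$ for the common
rays. By Lemma~\ref{lem:top}~(3) and (2), the set $\Omega$ where all these functions
are positive is acyclic.

Clearly $|A|\subset\Omega$. Let $z\in\Omega$. On the vertices of the simplex carrying
$z$, each $h_v$ takes at most two values, and these are consecutive integers. For
$v\in\tau(1)$ we have $H_v(z)>a_v-2\kappa$. So the vertices with $h_v<a_v$ have total
barycentric weight less than $2\kappa$. The same holds for each of the at most $2n$
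inequalities defining $A$. Hence $z$ has positive weight at a vertex in $A$.

Thus $\Omega$ lies in the open star of $|A|$. So $|A|$ is a retract of $\Omega$, and it
is acyclic.
\end{proof}

For $m\in\ZZ^n$ and $v\in\Sigma(1)$, we define a simplicial complex
\[
\Gamma_v(m)=\{J\subset[n]\ ;\ h_v(m-e_J)=h_v(m)\}.
\]

\begin{prop}\label{prop:koszul}
Suppose that $h_{v'}(m-\one)=h_{v'}(m)$ for some $v'\in\Sigma(1)$. Let
$\sigma\in\Sigma$. Then $\bigcap_{v\in I}\Gamma_v(m)$ is acyclic for every nonempty
$I\subset\sigma(1)$.
\end{prop}
\begin{proof}
We may discard the $v$ for which $\Gamma_v(m)$ is the full simplex. So we assume that
$h_v(m-\one)=h_v(m)-1$ for $v\in I$. In particular $v'\notin I$. By
Lemma~\ref{lem:top}~(2), it suffices to show, for all such $I$, that
$\Gamma=\bigcup_{v\in I}\Gamma_v(m)$ is acyclic.

Let $\theta$ be the edge of $\cT$ joining $m-\one$ and $m$. Its link $Z$ has the
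vertices $m-e_J$ with $\emptyset\neq J\neq[n]$. It is the barycentric subdivision of
the boundary of the simplex on $[n]$. The full subcomplex $\Gamma'\subset Z$ on the
$J\in\Gamma$ is the barycentric subdivision of $\Gamma$.

Take $\eta=\eta_0$, so that all coordinates of $\tilde v'$ are positive. Note that
$h_{v'}$ is constant on the vertices of $\theta$ and $Z$. For $v\in I$ put
\[
g_v=F_v-\frac{1+\eps\,\tilde v\cdot\one}{\eps\,\tilde v'\cdot\one}\,F_{v'}.
\]
Then $g_v$ is constant on $\theta$, and
\[
\lim_{\eps\to0}\bigl(g_v(m-e_J)-g_v(m)\bigr)
=h_v(m-e_J)-h_v(m)+\frac{\tilde v'\cdot e_J}{\tilde v'\cdot\one}.
\]
The last fraction lies strictly between $0$ and $1$. So for small $\eps$, the value
$g_v(m-e_J)-g_v(m)$ is positive if $J\in\Gamma_v(m)$ and negative otherwise.

A positive combination of the $g_v$ has the form $F_\lambda-F_{\lambda'}$. Here
$\lambda$ lies in the cone spanned by $I$, and $\lambda'$ is a positive multiple of
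$v'$, so $\lambda\neq\lambda'$. By Proposition~\ref{prop:link}~(1) and
Lemma~\ref{lem:top}~(3), the set
\[
\Omega=\bigcup_{v\in I}\{z\in Z\ ;\ g_v(z)>g_v(m)\}
\]
is acyclic. A simplex of $\Gamma'$ is a chain whose largest member lies in some
$\Gamma_v(m)$. Then all its members do, so $\Gamma'\subset\Omega$. A simplex of $Z$
with no vertex in $\Gamma'$ does not meet $\Omega$. So $\Omega$ lies in the open star
of $\Gamma'$, and $\Gamma'$ is a retract of $\Omega$.
\end{proof}

\section{Full faithfulness}\label{sec:ff}

\subsection{Extensions of monomial modules}
Call $A\subset\ZZ^n$ an \emph{upper set} if $A+\ZZ^n_{\geq0}\subset A$. The span $k[A]$
of the monomials $x^m$ with $m\in A$ is then a $\ZZ^n$-graded $S$-module.

\begin{lemma}\label{lem:ext}
For upper sets $A$ and $A'$, the $\Ext$ groups in the category of graded modules are
\[
\Ext^i(k[A],k[A'])=H^i(|A|,|A\setminus A'|).
\]
\end{lemma}
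\begin{proof}
The Koszul resolution of the diagonal gives a graded free resolution of $k[A]$. It has
one generator of degree $m+e_J$ in homological degree $|J|$ for each $m\in A$ and
$J\subset[n]$. Applying $\Hom(-,k[A'])$, we obtain the cubical cochains on the cubes
$[m,m+e_J]$ with $m\in A$ and $m+e_J\in A'$. These are the cubes with all vertices in
$A$ but not all vertices in $A\setminus A'$.

The sets $A$ and $A\setminus A'$ are convex for the order, and a simplex
$m_0<\dots<m_l$ lies in the cube $[m_0,m_l]$. So for either set, the union of its cubes
is its full subcomplex in $\cT$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ff}}
Suppose that $K_Y$ is Cartier and $f$-nef. Then $(M,\Sigma)$ is admissible, and $Y$ is
nonsingular by Lemma~\ref{lem:order}~(1).

The functor $\Phi$ lifts to a functor from torus-equivariant quasi-coherent complexes
on $Y$ to complexes of $\ZZ^n$-graded $S$-modules. Let $\tau\in\Sigma$ and
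$a\in\ZZ^{\tau(1)}$. We denote by $\Theta(\tau,a)$ the direct image on $Y$ of the line
bundle $O(-\sum a_vD_v)$ on $Y_\tau$. Since $p^{-1}(Y_\tau)$ is affine,
\eqref{eq:taut} gives
\begin{equation}\label{eq:theta}
\Phi(\Theta(\tau,a))=k[A(\tau,a)],\qquad
A(\tau,a)=\{m\ ;\ h_v(m)\geq a_v\text{ for }v\in\tau(1)\}.
\end{equation}

We compare the equivariant groups $\Ext^*(\Theta(\tau,a),\Theta(\tau',b))$ with
$\Ext^*(k[A],k[A'])$, where $A=A(\tau,a)$ and $A'=A(\tau',b)$. Put
\[
Q=\{v\in\tau'(1)\ ;\ v\notin\tau\text{ or }a_v<b_v\}.
\]
Since the $h_v$ are non-decreasing,
\[
|A\setminus A'|=\bigcup_{v\in Q}\bigl|A\cap\{h_v\leq b_v-1\}\bigr|.
\]
By Proposition~\ref{prop:box}, $|A|$ and all intersections of the subcomplexes on the
right are acyclic. If $Q\neq\emptyset$, then $|A\setminus A'|$ is acyclic by
Lemma~\ref{lem:top}~(2), and $\Ext^*(k[A],k[A'])=0$ by Lemma~\ref{lem:ext}. If
$Q=\emptyset$, then $A\subset A'$, and $\Ext^*(k[A],k[A'])$ is spanned by the inclusion.

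By adjunction, the groups on $Y$ can be computed on $Y_{\tau'}$. Equivariant
quasi-coherent sheaves on $Y_{\tau'}$ are the same as $\ZZ^{\tau'(1)}$-graded modules over
the polynomial ring with variables indexed by $\tau'(1)$. Our two sheaves correspond to
the upper sets
\[
\{z\ ;\ z(v)\geq a_v\text{ for }v\in\tau(1)\cap\tau'(1)\}
\quad\text{and}\quad\{z\ ;\ z\geq b\}.
\]
The same computation applies, and the sets which occur are now nonempty products of
intervals. So the groups vanish if $Q\neq\emptyset$, and they are spanned by the inclusion
$\Theta(\tau,a)\subset\Theta(\tau',b)$ if $Q=\emptyset$. As $\Phi$ preserves these
inclusions, it induces isomorphisms on all these $\Ext$ groups.

Every equivariant line bundle has a finite \v Cech resolution by finite sums of sheaves
$\Theta(\tau,a)$. Hence $\Phi$ induces isomorphisms on the equivariant $\Ext$ groups
between line bundles. Summing over all twists by characters in $M$, we obtain the $\Ext$
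groups in $D(Y)$ on one side and those in $D^G(U)$ on the other. Every line bundle on $Y$
admits a linearization, and line bundles generate $D(Y)$ as a thick subcategory. Therefore
$\Phi$ is fully faithful.

Conversely, suppose that $\Phi$ is fully faithful. Since $\Phi(O_y)=O_{Z_y}$, we have
$\Ext^i(O_y,O_y)=0$ for $i>n$. So $Y$ is nonsingular. The $\cM_\rho$ are globally
generated, so they have no higher cohomology \cite[Theorem~9.2.3]{CLS}. Together with
\eqref{eq:taut}, this gives $\Phi(O_Y)=O_U$.

The right adjoint of $\Phi$ is $B\mapsto[p_*q^!B]^G$, and it must send $O_U$ back to
$O_Y$. We have
\begin{equation}\label{eq:dual}
q^!\omega_U=\omega_\cZ=p^!\omega_Y,\qquad
p_*\omega_\cZ=\bigoplus_\rho\cM_\rho^\vee\otimes\omega_Y\otimes\rho^*,
\end{equation}
and $\omega_U=O_U\otimes\rho(\one)$. Hence
$O_Y\simeq\cM_{\rho(-\one)}^\vee\otimes\omega_Y$. So $\omega_Y$ is a globally generated
line bundle, and $K_Y$ is Cartier and $f$-nef.

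The last assertion follows as in \cite[\S8]{BKR01}. The finite morphism $Y\to\GHilb(U)$
is injective, because $\Hom_G(O_{Z_y},O_{Z_{y'}})=0$ for $y\neq y'$. Its differential at
$y$ is the isomorphism
\[
\Ext^1(O_y,O_y)\to\Ext^1_G(O_{Z_y},O_{Z_y})=\Hom_G(I_y,O_{Z_y}).
\]
So it is a closed immersion, and $\GHilb(U)$ has tangent spaces of dimension $n$ along
its image. Hence the image is also open. \qed

\section{Special representations}\label{sec:special}
In this section $K_Y$ is Cartier and $f$-nef. We identify $\omega_Y$ with
$O_Y(-\sum D_v)$. For $m\in\ZZ^n$, consider the condition
\begin{equation}\label{eq:W}
h_v(m-\one)=h_v(m)-1\quad\text{for all }v\in\Sigma(1).
\end{equation}
It says that $\cL_{m-\one}=\cL_m\otimes\omega_Y$, and it depends only on $\rho(m)$.

\subsection{Criteria for special representations}
\begin{lemma}\label{lem:W}
Let $\rho=\rho(m)$.
\begin{enumerate}
\item If $f_*(\cM_\rho\otimes\omega_Y)$ is reflexive, then \eqref{eq:W} holds.
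\item If \eqref{eq:W} holds, then $\Phi(\cM_\rho^\vee)\simeq O_U\otimes\rho$.
\item If \eqref{eq:W} fails, then $\Psi(O_0\otimes\rho^*)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1). Let $y\in M$ with $y\leq m-\one$. Then $x^{-y}$ is a section of
$\cL_m\otimes\omega_Y$ at the generic points of the divisors $D_{e_j}$, hence away from the
exceptional divisors. By reflexivity it is a global section. So $v\cdot y\leq h_v(m)-1$
for all $v$, that is, $h_v(m-\one)\leq h_v(m)-1$. Equality holds by
Lemma~\ref{lem:jump}~(1).

We prove (2), working equivariantly for the diagonal torus of $\GL(n,k)$. By
\eqref{eq:taut} and \eqref{eq:W}, the sheaf $p_*p^*\cL_m^\vee$ has the direct summands
$x^mO_Y$ and $x^{m-\one}\omega_Y$. The inclusion of the first gives a morphism
$\alpha:x^mS\to\Phi(\cL_m^\vee)$. By duality for $p$ and \eqref{eq:dual}, the projection to
the second gives a nonzero morphism $p^*\cL_m^\vee\to x^{m-\one}q^!\omega_U$. By duality for
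$q$ we obtain
\[
\beta:\Phi(\cL_m^\vee)\to x^{m-\one}\omega_U=x^mS.
\]
The scheme $\cZ$ is integral and $q$ is birational, so $\alpha$ and $\beta$ are isomorphisms
at the generic point of $U$. Thus $\beta\alpha$ is a nonzero endomorphism of $x^mS$
preserving the grading, hence a nonzero scalar.

So $O_U\otimes\rho$ is a direct summand of $\Phi(\cM_\rho^\vee)$. By Theorem~\ref{thm:ff},
the endomorphism ring of $\Phi(\cM_\rho^\vee)$ is the domain $S^G$. This proves (2).

We prove (3). Let $\sigma$ be a maximal cone and $A=A(\sigma,0)$. By \eqref{eq:theta}, the
cohomology of $\Psi(O_0\otimes\rho^*)$ on $Y_\sigma$ is the $\rho$-part of
$\Tor^S_*(k[A],k)$. As \eqref{eq:W} depends only on $\rho$, it suffices to show that this
$\Tor$ vanishes in degree $m$.

If $m\notin A$, the Koszul complex is zero in degree $m$. If $m\in A$, it is the augmented
chain complex of $\{J;\ m-e_J\in A\}$. By Lemma~\ref{lem:jump}~(1), this simplicial complex
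is the intersection of the $\Gamma_v(m)$ over those $v\in\sigma(1)$ with $h_v(m)=0$. It is
the full simplex if there is no such $v$, and otherwise it is acyclic by
Proposition~\ref{prop:koszul}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:special}}
By the projection formula,
\begin{equation}\label{eq:proj}
\bigl[\Phi(\cF)\otimes^{\bL}_Sk\otimes\rho^*\bigr]^G
=\bR\Gamma\bigl(Y,\cF\otimes^{\bL}\Psi(O_0\otimes\rho^*)\bigr)
\qquad(\cF\in D(Y)).
\end{equation}

Suppose that (a) holds. Grothendieck duality for $f$ gives
\[
f_*(\cM_\rho\otimes\omega_Y)=\mathcal{H}om(f_*\cM_\rho^\vee,\omega_X),
\]
which is reflexive. If (b) holds, the same sheaf is an isotypic component of $S$, so it is
again reflexive. In either case \eqref{eq:W} holds by Lemma~\ref{lem:W}~(1).

Conversely \eqref{eq:W} implies (b), and it implies (c) by Lemma~\ref{lem:W}~(2). Condition
(c) implies (a) by taking invariants. It implies (d) by \eqref{eq:proj} with
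$\cF=\cM_\rho^\vee$. Finally (d) implies \eqref{eq:W} by Lemma~\ref{lem:W}~(3). This proves
(1).

Let $\cF$ be a line bundle, with a linearization. By \eqref{eq:proj} and (d), the minimal
graded free resolution of $\Phi(\cF)$ involves only modules $O_U\otimes\rho$ with $\rho$
special. By (c) and Theorem~\ref{thm:ff}, $\cF$ lies in the triangulated subcategory
generated by the $\cM_\rho^\vee$ with $\rho$ special. So these bundles generate $D(Y)$ as a
thick subcategory. They have no higher $\Ext$ groups between them, again by (c) and
Theorem~\ref{thm:ff}. Hence their sum is a tilting bundle, and so is its dual. Since $D(Y)$
is idempotent complete, the essential image of $\Phi$ is as stated.

The group $K_0(Y)$ of a nonsingular toric variety is generated by line bundles, hence by the
$\cM_\rho^\vee$ with $\rho$ special. These classes are independent, because
$\cF\mapsto\Phi(\cF)\otimes^{\bL}_Sk$ sends them to distinct basis elements of the
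representation ring of $G$. Dualizing, we obtain (2).

Part (3) follows from (d) and \eqref{eq:proj} with $\cF=O_y$. Indeed, an object of $D(Y)$ is
zero if and only if all its derived fibers vanish. \qed

\subsection{Proof of Theorem~\ref{thm:reid}}
Here $K_Y$ is trivial, so Theorems~\ref{thm:ff} and~\ref{thm:special} apply. We have
$\one\in M$, and crepancy means that $v\cdot\one=1$ for all $v\in\Sigma(1)$. Hence
\eqref{eq:W} holds for all $m$, and every $\rho$ is special. The $O_U\otimes\rho$ generate
$D^G(U)$, so $\Phi$ is an equivalence. The other assertions are contained in
Theorem~\ref{thm:special}~(2). \qed

\begin{rem}\label{rem:cells}
A general one-parameter subgroup in the interior of $\RR^n_{\geq0}$ paves $Y$ by affine
spaces, one for each maximal cone. The structure sheaves of their closures form a basis of
$K_0(Y)$. So the number of special representations is the number of maximal cones.

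For $k=\mathbb C$, the leading terms of the Chern characters of these sheaves form a
$\ZZ$-basis of $H^*(Y,\ZZ)$. Each of the sheaves is an integral combination of tautological
bundles in $K_0(Y)$. This gives a basis of cohomology of the kind asked for in
\cite[Main Conjecture~4.1]{Reid97}, though not an explicit recipe as in \cite{Craw05}.
\end{rem}

\section{Examples}\label{sec:examples}

\subsection{The cyclic group $\langle\frac1r(1,\dots,1)\rangle$}
For $r\geq2$, the variety $Y$ is the total space of $O(-r)$ on $\bP^{n-1}$. It is always
nonsingular, but $K_Y$ is nef only for $r\geq n$. So smoothness of $Y$ does not suffice in
Theorem~\ref{thm:ff}. The exceptional ray $v=\one/r$ has
$h_v(m)=\lfloor\one\cdot m/r\rfloor$. For $r\geq n$, condition \eqref{eq:W} selects the
tautological bundles $O,O(1),\dots,O(n-1)$, and we recover Beilinson's collection.

\subsection{The cyclic group $\langle\frac1{t^n-1}(1,t,\dots,t^{n-1})\rangle$}
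Let $t\geq2$, and index the coordinates by $\ZZ/n$. Let $A\subset\ZZ/n$ be nonempty. For
each $j$, let $s(j)\in\{1,\dots,n\}$ be minimal with $j-s(j)\in A$. Put
\[
u_j=\begin{cases}
t^{s(j)}e_{j-s(j)}-e_j&(j\in A),\\
e_j-t^{s(j)}e_{j-s(j)}&(j\notin A).
\end{cases}
\]
These vectors lie in $M$ and have determinant $\pm(t^n-1)$, so they form a basis of $M$.
Suitably numbered, they satisfy Theorem~\ref{thm:structure}~(1) and have positive column
sums. So the dual cone $\sigma_A$ lies in $\RR^n_{\geq0}$.

Let $C_A$ be the set of proper divisors of the monomial
$\prod_{j\in A}x_{j-s(j)}^{t^{s(j)}-1}=x^{u_A}$. It has $t^n-1$ elements. Every monomial of
$S$ is the product of an element of $C_A$ and a monomial in the $x^{u_j}$. To see this,
eliminate the $x_j$ with $j\notin A$, and then reduce the exponents. The denominator of each
$x^{u_j}$ lies in $C_A$. Hence $\sigma_A$ is a maximal cone of $\Sigma$, and $C_A$ is a basis
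of the corresponding cluster.

Adding $j$ to $A$, or removing it, changes the sign of $u_j$ and changes the other rows by
multiples of $u_j$. For $A=\{j\}$ the wall of $u_j$ lies in the boundary. So the family of the
$\sigma_A$ is closed under crossing walls, and $\Sigma$ has exactly these $2^n-1$ maximal
cones. With $w=\sum_ju_j$, one checks that $x^{w-\one}\in C_A$. Hence
$r_{\sigma_A}(-\one)=-w$, so $\omega_Y=\cL_{-\one}$ is globally generated, and
Theorems~\ref{thm:ff} and~\ref{thm:special} apply.

For $t=2$ we have $G\subset\SL(n,k)$, and $Y$ is a crepant resolution. The case $n=4$ is the
example $\frac1{15}(1,2,4,8)$ noted in \cite{DHZ06}. The rays of $\sigma_{\ZZ/n}$ give $n$
complete divisors, so $\dim Y\times_XY\geq2n-2$. Thus for $n\geq4$ the hypothesis of
\cite{BKR01} fails, while $\Phi$ is an equivalence by Theorem~\ref{thm:reid}.

For arbitrary $t$, the cluster of $\sigma_{\ZZ/n}$ is defined by the ideal
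\[
\bigl(x_1^t,\dots,x_n^t,\ (x_1\cdots x_n)^{t-1}\bigr).
\]
The minimal resolution of its structure sheaf has a generator of degree $te_J$ for each proper
subset $J\subset\ZZ/n$. We have $\rho(te_J)=\rho(e_{J+1})$, and these $2^n-1$ representations
are distinct. By Theorem~\ref{thm:special}~(3) and Remark~\ref{rem:cells}, the special
representations are exactly the $\rho(e_J)$ with $J\neq\ZZ/n$. For $n=2$ they are the
representations spanned by $1$, $x_1$ and $x_2$, in agreement with \cite{Wunram88}.

\end{document}
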